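\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\tE}{\mathtt{E}}
\newcommand{\kk}{\Bbbk}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\FPdim}{\operatorname{FPdim}}
\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Comod}{\mathsf{Comod}}
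\newcommand{\Vect}{\mathsf{Vec}}
\newcommand{\sVect}{\mathsf{sVec}}
\newcommand{\oH}{\overline{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\makeatletter
\let\c@equation\c@theorem
\makeatother

\title{Extensions and factorizations of finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in characteristic zero, every extension of finite tensor categories is Morita equivalent to a group-graded extension of a Deligne product. The proof rests on an isomorphism of end algebras, which lifts the end algebra of each factor of an exact factorization to the Drinfeld center. We then settle the extension problem for weakly group-theoretical fusion categories: this class is closed under extensions, and also under factorizations that need not be exact. The same holds for unitarizable fusion categories. In the Hopf case, an extension of a simple noncocommutative Hopf algebra by a simple noncommutative one is a tensor product, and a semisimple Hopf algebra is weakly group-theoretical whenever its composition factors are.
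\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Extensions are a basic means of assembling Hopf algebras and tensor categories from smaller pieces. They supply many of the known semisimple Hopf algebras, and they organize most classification results in low dimension. When the kernel is commutative and the quotient is cocommutative, an extension of Hopf algebras is governed by finite groups and their cohomology. In general, it is described by an action, a coaction, and two non-abelian cocycles \cite{AD}, and little can be read off from these data. The aim of this article is to show that finite groups account for everything that distinguishes an extension from a product.

\smallskip

All tensor categories below are finite over an algebraically closed field $\kk$. In this section, $\kk$ has characteristic zero unless we say otherwise. The following notions are recalled in detail in \S\ref{sec:prelim}.

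\begin{itemize}
\item $\cB$ is an {\it extension of $\cC$ by $\cA$} if there is an exact sequence $\cA\to\cB\to\cC\boxtimes\Fun(\cM,\cM)$ with respect to an $\cA$-module category $\cM$ \cite{EG}. The case $\cM=\Vect$ is due to Brugui\`eres--Natale \cite{BN}, and includes extensions of Hopf algebras.
\smallskip
\item Tensor subcategories $\cA,\cC\subset\cB$ form a {\it factorization} if the objects $A\otimes C$ generate $\cB$ under sums and subquotients. It is {\it exact} if $\otimes:\cA\boxtimes\cC\to\cB$ is an equivalence of abelian categories \cite{Gel,BG}.
\smallskip
\item A fusion category is {\it weakly group-theoretical} if it is Morita equivalent to one obtained from $\Vect$ by a sequence of group-graded extensions \cite{ENO11}.
\end{itemize}

Weakly group-theoretical categories satisfy the analogue of Kaplansky's sixth conjecture, and Etingof--Nikshych--Ostrik asked whether they exhaust the fusion categories of integer dimension \cite{ENO11}. An inductive approach to that question needs an answer to the following one; see \cite{AM,Gel,Nat18,Nat21}.

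\medskip

\noindent{\bf The extension problem.} Is an extension of weakly group-theoretical fusion categories, or of weakly group-theoretical Hopf algebras, again weakly group-theoretical?

\medskip

The answer is positive for abelian extensions of Hopf algebras \cite{Nat03}, and for graded extensions and equivariantizations \cite{ENO11}. The smaller class of group-theoretical categories is not closed under extensions \cite{Nik}. Gelaki showed that every extension of fusion categories is Morita equivalent to an exact factorization \cite{Gel}, and Basak--Gelaki removed semisimplicity \cite{BG}. The closest earlier work is that of M\"uller--Pe\~na Pollastri--Plavnik \cite{MPP}. They showed that the fusion {\it ring} of an exact factorization is a bicrossed product, and deduced that its adjoint subcategory and universal grading group inherit exact factorizations. The fusion ring does not see the associator, however, and to our knowledge the extension problem has remained open.

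\smallskip

Our approach comes from the work of Walton--Yadav on nondegenerate module categories \cite{WY}. They attach to a module category $\cM$ the end algebra $\tE_\cM$, obtained from the right adjoint of the action functor, and prove that this adjunction is monadic. This lets them express a Deligne product decomposition as the invertibility of a morphism into $\tE_\cM$. We do the same for factorizations. Take $\tE_\cA:=\int_{A\in\cA}A\otimes A^*$, and let $\tE_{\cB/\cC}$ be the end algebra of $\cB$ relative to right multiplication by $\cC$. There is a canonical morphism
\[
\theta:\tE_{\cB/\cC}\longrightarrow\tE_\cA,
\]
which is monic for every factorization and invertible for an exact one [Proposition~\ref{prop:theta}]. Its source lies in the Drinfeld center of $\cB$, while its target lies in $\cA$. So $\tE_\cA$ commutes with all of $\cB$, even though $\cA$ and $\cC$ need not commute.

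\smallskip

Write $\cA_\ad$ for the tensor subcategory generated by $\tE_\cA$. It is the trivial component of a grading of $\cA$ by a finite group $U(\cA)$ [Proposition~\ref{prop:grading}]. Our main result is as follows.

\begin{theorem}[Theorem~\ref{thm:main}, Corollary~\ref{cor:ext}]
Let $\cA,\cC\subset\cB$ be an exact factorization of finite tensor categories. Then, in any characteristic,
\[
\cB_\ad\;\simeq\;\cA_\ad\boxtimes\cC_\ad
\]
as tensor categories. In characteristic zero, $\cB$ is a graded extension of this Deligne product. Consequently, every extension of $\cC$ by $\cA$ with respect to $\cM$ is Morita equivalent to a graded extension of $(\cA^*_\cM)_\ad\boxtimes\cC_\ad$. \qed
\end{theorem}

This solves the extension problem. In fact, the injectivity of $\theta$ suffices for that purpose, so exactness can be dropped.

\begin{theorem}[Theorem~\ref{thm:closure}, Corollary~\ref{cor:wgt}]
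Let $\cB$ be a fusion category which is an extension of $\cC$ by $\cA$, or which has a factorization into $\cA$ and $\cC$. If $\cA$ and $\cC$ are weakly group-theoretical, then so is $\cB$. Over $\mathbb{C}$, if $\cA$ and $\cC$ are unitarizable, then so is $\cB$. \qed
\end{theorem}

For Hopf algebras, which need not be semisimple, the conclusions can be made concrete.

\begin{theorem}[Theorems~\ref{thm:hopf},~\ref{thm:factors}, Corollary~\ref{cor:split}]
Let $H$ be a finite-dimensional Hopf algebra, with a normal Hopf subalgebra $K$ and quotient $\oH$.
\begin{enumerate}[\upshape (a)]
\item There is a Hopf subalgebra $C\subset H$ commuting with $K$, such that $KC$ is the algebra of coinvariants of a Hopf surjection from $H$ onto a group algebra.
\item If $K$ is simple and noncommutative, and $\oH$ is simple and noncocommutative, then $H\cong K\otimes\oH$ as Hopf algebras.
\item Let $H_1,\dots,H_r$ be the composition factors of $H$ that are neither commutative nor cocommutative. Then $\Rep(H)$ is obtained from $\Rep(H_1)\boxtimes\dots\boxtimes\Rep(H_r)$ by Morita equivalences and graded extensions. \qed
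\end{enumerate}
\end{theorem}

Hence Kaplansky's sixth conjecture holds for every semisimple Hopf algebra with weakly group-theoretical composition factors [Corollary~\ref{cor:hopf}]. This extends the theorem of Montgomery--Witherspoon on semisolvable Hopf algebras \cite{MW}. We do not decide whether all semisimple Hopf algebras are weakly group-theoretical; that question is reduced here to the simple ones.

\section{Preliminaries on tensor categories and their extensions}\label{sec:prelim}

Here we fix conventions on tensor categories and their centers [\S\ref{ss:tensor}], and recall gradings and Morita equivalence [\S\ref{ss:morita}], factorizations and extensions [\S\ref{ss:fact}], and end algebras [\S\ref{ss:end}]. A general reference is \cite{EGNO}.

\begin{hypothesis}
The field $\kk$ is algebraically closed, and has arbitrary characteristic until \S\ref{sec:closure}. Tensor categories are finite and strict. Functor categories consist of $\kk$-linear right exact functors.
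\end{hypothesis}

\subsection{Tensor categories and centers}\label{ss:tensor}
The left dual $X^*$ of an object $X$ comes with morphisms $\mathrm{ev}_X:X^*\otimes X\to\one$ and $\mathrm{coev}_X:\one\to X\otimes X^*$. The right dual is ${}^*X$. An object is {\it trivial} if it is a direct sum of copies of $\one$.

A {\it tensor subcategory} is a full subcategory containing $\one$ and closed under direct sums, subquotients, tensor products and duals. We write $\langle X\rangle$ for the one generated by $X$. A tensor functor $F$ is {\it surjective} if each object of its target is a subquotient of some $F(X)$. Projective objects are injective, so each of them is then a direct summand of some $F(X)$. Thus every object of the target is a {\it quotient} of some $F(X)$.

An object of the Drinfeld center $\cZ(\cB)$ is an object $V\in\cB$ with a natural isomorphism $c^V_X:X\otimes V\to V\otimes X$ such that $c^V_{X\otimes Y}=(c^V_X\otimes\id_Y)(\id_X\otimes c^V_Y)$. The forgetful functor $\cZ(\cB)\to\cB$ is surjective. Two objects $V,W\in\cZ(\cB)$ {\it centralize} each other if $c^V_Wc^W_V=\id$, and $\cK'$ denotes the centralizer of a tensor subcategory $\cK\subset\cZ(\cB)$. By \cite[\S4]{Shi19}, we have
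\begin{equation}\label{eq:double}
\cK''=\cK,\qquad\FPdim(\cK)\FPdim(\cK')=\FPdim(\cZ(\cB)).
\end{equation}

\subsection{Gradings and Morita equivalence}\label{ss:morita}
We call $\cB$ a {\it graded extension} of $\cD$ if $\cB=\bigoplus_{g\in G}\cB_g$ for a finite group $G$, where each $\cB_g$ is nonzero, $\cB_g\otimes\cB_h\subset\cB_{gh}$, and $\cB_1\simeq\cD$. Simple objects $X,Y$ have the same degree exactly when $X\otimes Y^*\in\cB_1$. So the subcategory $\cB_1$ determines $G$.

For an indecomposable exact left $\cA$-module category $\cM$, the {\it dual} $\cA^*_\cM$ is the tensor opposite of the category $\Fun_\cA(\cM,\cM)$ of module endofunctors. Tensor categories of this form are {\it Morita equivalent} to $\cA$.

\subsection{Factorizations and extensions}\label{ss:fact}
Tensor subcategories $\cA,\cC\subset\cB$ form a {\it factorization} if every object of $\cB$ is a subquotient of a direct sum of objects $A\otimes C$, with $A\in\cA$ and $C\in\cC$. It is {\it exact} if $\otimes:\cA\boxtimes\cC\to\cB$ is an equivalence of abelian categories. Taking duals shows that both conditions are symmetric in $\cA$ and $\cC$. In the exact case,
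\begin{equation}\label{eq:hom}
\Hom_\cB(A\otimes C,\,A'\otimes C')\;\cong\;\Hom_\cA(A,A')\otimes_\kk\Hom_\cC(C,C'),
\end{equation}
and likewise with the factors in the other order.

Now let $\cA\subset\cB$ be a tensor subcategory, and $\cM$ an indecomposable exact $\cA$-module category. Following \cite{EG}, $\cB$ is an {\it extension of $\cC$ by $\cA$ with respect to $\cM$} if the action $\cA\to\Fun(\cM,\cM)$ extends to an exact, surjective, monoidal functor $F:\cB\to\cC\boxtimes\Fun(\cM,\cM)$ with two properties. First, $F(X)\in\Fun(\cM,\cM)$ only for $X\in\cA$. Second, the largest subobject of $F(X)$ lying in $\Fun(\cM,\cM)$ is the image of a subobject of $X$.

\begin{proposition}[\cite{Gel,BG}]\label{prop:gelaki}
In this situation, $\cB$ is Morita equivalent to a tensor category with an exact factorization into $\cA^*_\cM$ and $\cC$.
\end{proposition}

\begin{proof}
We recall the argument. By \cite{EG}, $\cN:=\cC\boxtimes\cM$ is an indecomposable exact $\cB$-module category, and the canonical functor $\cB\boxtimes_\cA\cM\to\cN$ is an equivalence. Hence
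\[
\Fun_\cB(\cN,\cN)\;\simeq\;\Fun_\cA(\cM,\cC\boxtimes\cM)\;\simeq\;\cC\boxtimes\Fun_\cA(\cM,\cM).
\]
Here $C\boxtimes T$ corresponds to the endofunctor induced from $T$, followed by right multiplication by $C$. This is the required factorization of $\cB^*_\cN$.
\end{proof}

\subsection{End algebras}\label{ss:end}
The {\it end algebra} of $\cC$ is $\tE_\cC:=\int_{X\in\cC}X\otimes X^*$, with projections $\pi_X$. It is also known as the adjoint algebra; see \cite{Shi20}, and \cite{SY} for recent developments. It is the value at $\Id$ of the right adjoint of the action functor $\cC\to\Fun(\cC,\cC)$. That is,
\[
\Hom_\cC(Y,\tE_\cC)\;\cong\;\Nat(Y\otimes-,\,\Id).
\]
The universal natural transformation $\epsilon_M:\tE_\cC\otimes M\to M$ makes each $M\in\cC$ an $\tE_\cC$-module. The unit $\one\to\tE_\cC$ is monic.

If $\cC$ is a tensor subcategory of $\cB$, the inclusion has a left adjoint, so it preserves ends. Thus
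\begin{equation}\label{eq:end}
\Hom_\cB(Y,\tE_\cC)\;\cong\;\textstyle\int_{X\in\cC}\Hom_\cB(Y\otimes X,X)\qquad\text{for all }Y\in\cB.
\end{equation}
We also need the following consequence of monadicity, in the case of the regular module category.

\begin{proposition}[{\cite[\S\S4.3, 4.4]{WY}}]\label{prop:WY}
The functor
\[
\cC\boxtimes\cC\to\tE_\cC\text{-}\mathsf{Mod}(\cC),\qquad M\boxtimes W\mapsto(M\otimes W,\;\epsilon_M\otimes\id_W)
\]
is an equivalence of categories. \qed
\end{proposition}

\section{Relative end algebras}\label{sec:rel}

In this section, we lift relative end algebras to the center [\S\ref{ss:rel}], compute them for a factorization [\S\ref{ss:theta}], and identify the subcategory generated by an end algebra [\S\ref{ss:ad}].

\subsection{The central structure}\label{ss:rel}
Let $\cC$ be a tensor subcategory of $\cB$. For $Y,X\in\cB$, let $\Nat_\cC(Y,X)$ be the space of natural transformations $\eta_M:Y\otimes M\to X\otimes M$, for $M\in\cB$, such that
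\[
\eta_{M\otimes C}=\eta_M\otimes\id_C\qquad\text{for all }C\in\cC.
\]
The functor $\Nat_\cC(-,\one)$ is a left exact subfunctor of $\Hom_\cB(-,\tE_\cB)$, so it is representable.

\begin{definition}
The {\it relative end algebra} $\tE_{\cB/\cC}$ is the object representing $\Nat_\cC(-,\one)$. Its universal element is again denoted by $\epsilon_M:\tE_{\cB/\cC}\otimes M\to M$.
\end{definition}

For $\cC=\Vect$ we recover $\tE_\cB$. For fusion categories, these are the algebras that occur in \cite[Theorem~4.10]{DMNO}. The next lemma is an instance of the construction in \cite[Proposition~6.1]{BN}, which is also used in \cite[\S4.3]{WY}.

\begin{lemma}\label{lem:central}
The object $\tE:=\tE_{\cB/\cC}$ has a unique half-braiding $c^\tE$ such that, for all $X,M\in\cB$,
\begin{equation}\label{eq:central}
\epsilon_{X\otimes M}\circ(c^\tE_X\otimes\id_M)=\id_X\otimes\epsilon_M.
\end{equation}
\end{lemma}

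\begin{proof}
By rigidity, we have bijections
\begin{align*}
\Hom(Y,X\otimes\tE)&\cong\Hom(X^*\otimes Y,\tE)\cong\Nat_\cC(X^*\otimes Y,\one)\cong\Nat_\cC(Y,X),\\
\Hom(Y,\tE\otimes X)&\cong\Hom(Y\otimes{}^*X,\tE)\cong\Nat_\cC(Y\otimes{}^*X,\one)\cong\Nat_\cC(Y,X),
\end{align*}
natural in $Y$ and $X$. They send $f$ to $(\id_X\otimes\epsilon_M)(f\otimes\id_M)$ and to $\epsilon_{X\otimes M}(f\otimes\id_M)$, respectively. By Yoneda's lemma, \eqref{eq:central} defines a natural isomorphism $c^\tE_X:X\otimes\tE\to\tE\otimes X$. Applying \eqref{eq:central} twice shows that $(c^\tE_X\otimes\id_Y)(\id_X\otimes c^\tE_Y)$ satisfies the equation defining $c^\tE_{X\otimes Y}$.
\end{proof}

\begin{lemma}\label{lem:centralizer}
Suppose that $V\in\cZ(\cB)$ centralizes $\tE_{\cB/\cC}$.
\begin{enumerate}[\upshape (a)]
\item If $\cC=\Vect$, then $V$ is trivial as an object of $\cB$.
\item If $\cB$ is semisimple, then $V$ lies in $\cC$ as an object of $\cB$.
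\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tE:=\tE_{\cB/\cC}$. By assumption, $(c^\tE_V)^{-1}=c^V_\tE$. So \eqref{eq:central} with $X=V$ and $M=\one$, followed by the naturality of $c^V$, gives
\begin{equation}\label{eq:trivial-action}
\epsilon_V=(\id_V\otimes\epsilon_\one)\,c^V_\tE=\epsilon_\one\otimes\id_V.
\end{equation}

(a) By \eqref{eq:trivial-action}, $\id_V$ is a morphism between the $\tE$-modules attached to $V\boxtimes\one$ and to $\one\boxtimes V$ in Proposition~\ref{prop:WY}. It therefore comes from $\Hom(V,\one)\otimes_\kk\Hom(\one,V)$. Thus $V$ is a direct summand of a trivial object.

(b) The simple objects outside $\cC$ span a subcategory which is stable under right multiplication by $\cC$. So the projections $p_M$ onto the largest summand of $M$ lying in $\cC$ form an element of $\Nat_\cC(\one,\one)$. Hence $p_M=\epsilon_M(u\otimes\id_M)$ for some $u:\one\to\tE$. By \eqref{eq:trivial-action}, $p_V=p_\one\otimes\id_V=\id_V$.
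\end{proof}

\subsection{End algebras of a factorization}\label{ss:theta}
Let $\cA$ be a second tensor subcategory of $\cB$. By \eqref{eq:end}, restricting a natural transformation to the objects of $\cA$ defines a morphism
\[
\theta:\tE_{\cB/\cC}\longrightarrow\tE_\cA.
\]

\begin{proposition}\label{prop:theta}
If $\cA$ and $\cC$ form a factorization of $\cB$, then $\theta$ is monic. If the factorization is exact, then the following statements hold.
\begin{enumerate}[\upshape (a)]
\item $\theta$ is an isomorphism. In particular, $\tE_\cA$ and $\tE_\cC$ lift to $\cZ(\cB)$.
\item $\tE_\cB\cong\tE_\cC\otimes\tE_\cA$ in $\cB$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\eta\in\Nat_\cC(Y,\one)$ vanishes on $\cA$. Then it vanishes on each $A\otimes C$. It is a natural transformation between exact functors, so it also vanishes on subquotients of sums of such objects. Thus $\eta=0$, and $\theta$ is monic.

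Now let the factorization be exact. By the universal property of the Deligne product, a natural transformation $Y\otimes-\Rightarrow\Id_\cB$ is the same as a family of morphisms $Y\otimes A\otimes C\to A\otimes C$ natural in $A\in\cA$ and $C\in\cC$.

(a) A natural family $\eta_A:Y\otimes A\to A$ extends by $\eta_{A\otimes C}:=\eta_A\otimes\id_C$, and this extension lies in $\Nat_\cC(Y,\one)$. So $\theta$ is invertible. Lemma~\ref{lem:central} now lifts $\tE_\cA$ to the center. The statement for $\tE_\cC$ follows by exchanging $\cA$ and $\cC$.

(b) Using rigidity, \eqref{eq:end}, and the half-braiding of $\tE_\cC$, we compute, naturally in $Y$:
\begin{align*}
\Hom(Y,\tE_\cB)&\cong\textstyle\int_{A}\int_{C}\Hom(Y\otimes A\otimes C,\,A\otimes C)\;\cong\;\int_A\Hom(Y\otimes A,\,A\otimes\tE_\cC)\\
&\cong\textstyle\int_A\Hom(Y\otimes A,\,\tE_\cC\otimes A)\;\cong\;\Hom(Y,\,\tE_\cC\otimes\tE_\cA).\qedhere
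\end{align*}
\end{proof}

\subsection{Adjoint subcategories}\label{ss:ad}

\begin{definition}
The {\it adjoint subcategory} of $\cC$ is $\cC_\ad:=\langle\tE_\cC\rangle$.
\end{definition}

For a fusion category, $\tE_\cC$ is the sum of the objects $X\otimes X^*$ with $X$ simple, so this agrees with the definition of Gelaki--Nikshych \cite{GN}.

\begin{notation}
Let $\cT(\cC)\subset\cZ(\cC)$ be the tensor subcategory of objects that are trivial in $\cC$. An object $T\in\cT(\cC)$ is a vector space $T_0$ with a half-braiding, which we view as a natural family
\[
t_X\in\End(T_0)\otimes_\kk\End(X),\qquad X\in\cC.
\]
We say that $T$ {\it acts trivially} on $X$ if $t_X=\id$.
\end{notation}

\begin{lemma}\label{lem:acts}
Every $T\in\cT(\cC)$ acts trivially on $\cC_\ad$.
\end{lemma}

\begin{proof}
The objects on which $T$ acts trivially form a tensor subcategory, so it suffices to treat $\tE_\cC$. Take $X\in\cC$. Since $t$ is multiplicative, we can write
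\[
t_{X\otimes X^*}=\textstyle\sum_ia_i\otimes(f_i\otimes g_i^*),\qquad a_i\in\End(T_0),\quad f_i,g_i\in\End(X).
\]
For both $\phi=\mathrm{coev}_X$ and $\phi=\pi_X$, dinaturality gives $(f\otimes g^*)\phi=(fg\otimes\id)\phi$. The naturality of $t$ with respect to $\mathrm{coev}_X$, together with $t_\one=\id$, then yields $\sum_ia_i\otimes f_ig_i=\id$. Consequently,
\[
(\id\otimes\pi_X)\,t_{\tE_\cC}=t_{X\otimes X^*}\,(\id\otimes\pi_X)=\id\otimes\pi_X.
\]
The morphisms $\pi_X$ are jointly monic, so $t_{\tE_\cC}=\id$.
\end{proof}

\begin{proposition}\label{prop:grading}
Suppose that $\kk$ has characteristic zero, or that $\cC$ is semisimple. Then $\cC$ is a graded extension of $\cC_\ad$ by a finite group $U(\cC)$.
\end{proposition}

\begin{proof}
The semisimple case is \cite[Theorem~3.5]{GN}, so assume characteristic zero. The functor $T\mapsto T_0$ is a symmetric fiber functor on $\cT:=\cT(\cC)$. Hence $\cT\simeq\Rep(G)$ for a finite group scheme $G$, which is a finite group by Cartier's theorem.

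By naturality in $T$, the half-braidings with $X\in\cC$ are given by an element $\sum_gg\otimes p_{g,X}$ of $\kk G\otimes_\kk\End(X)$. Compatibility with the tensor product of $\cT$ says that the $p_{g,X}$ are orthogonal idempotents with sum $\id_X$. They are natural in $X$, so $\cC=\bigoplus_g\cC_g$. The half-braiding axiom says that $\cC_g\otimes\cC_h\subset\cC_{gh}$. Let $U(\cC)$ be the support of this grading. The component $\cC_1$ consists of the objects on which all of $\cT$ acts trivially, so $\cC_\ad\subset\cC_1$ by Lemma~\ref{lem:acts}.

For the converse, let $\cK\subset\cZ(\cC)$ be generated by $\tE_\cC$. Lemma~\ref{lem:centralizer}(a) gives $\cK'\subset\cT$, and so $\cT'\subset\cK$ by \eqref{eq:double}. Any $X\in\cC_1$ is a subquotient in $\cC$ of some $V\in\cZ(\cC)$, and hence of its component $V_1$ of degree $1$. Comparing degrees shows that the half-braiding of $V$ restricts to $V_1$. As $\cT$ acts trivially on $V_1$, we have $V_1\in\cT'\subset\cK$. The objects of $\cK$ lie in $\cC_\ad$, so $X\in\cC_\ad$.
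\end{proof}

\section{The structure of exact factorizations}\label{sec:main}

We now prove the main theorem [\S\ref{ss:main}], and apply it to extensions [\S\ref{ss:ext}].

\subsection{Splitting of the adjoint subcategory}\label{ss:main}

\begin{theorem}\label{thm:main}
Let $\cA,\cC\subset\cB$ be an exact factorization.
\begin{enumerate}[\upshape (a)]
\item The tensor product of $\cB$ induces an equivalence of tensor categories $\cA_\ad\boxtimes\cC_\ad\to\cB_\ad$.
\item Suppose that $\kk$ has characteristic zero, or that $\cB$ is semisimple. Then $\cB$ is a graded extension of $\cA_\ad\boxtimes\cC_\ad$. The group $U(\cB)$ is a product of two subgroups with trivial intersection, isomorphic to $U(\cA)$ and $U(\cC)$.
\end{enumerate}
\end{theorem}

Use Proposition~\ref{prop:theta}(a) to regard $\tE_\cA$ as an object of $\cZ(\cB)$, and let $\cK\subset\cZ(\cB)$ be the tensor subcategory it generates. The forgetful functor restricts to a surjective tensor functor $\cK\to\cA_\ad$. We want the half-braidings to descend along this functor, which requires the following lemma.

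\begin{lemma}\label{lem:natural}
Take $V,W\in\cK$, and let $f:V\to W$ be any morphism in $\cB$. Then, for all $C\in\cC_\ad$,
\[
c^W_C\,(\id_C\otimes f)=(f\otimes\id_C)\,c^V_C.
\]
\end{lemma}

\begin{proof}
First suppose that $V=\one$. Let $W_0$ be the largest trivial subobject of $W$ in $\cB$, and take $C\in\cC$. Since $W\in\cA$, \eqref{eq:hom} shows that every morphism from an object of $\cC$ to $W\otimes C$ factors through $W_0\otimes C$. Thus $W_0\otimes C$ is the largest subobject of $W\otimes C$ lying in $\cC$. In the same way, $C\otimes W_0$ is the largest such subobject of $C\otimes W$.

The isomorphism $c^W_C$ must identify these two subobjects. This makes $W_0$ an object of $\cT(\cC)$, which acts trivially on $\cC_\ad$ by Lemma~\ref{lem:acts}. Since $f$ factors through $W_0$, the identity follows.

In general, the morphisms satisfying the identity are closed under composition and tensor product. They include all morphisms of $\cK$. By the first case, they also include $\widehat f:=(f\otimes\id_{V^*})\,\mathrm{coev}_V:\one\to W\otimes V^*$. So they include $f=(\id_W\otimes\mathrm{ev}_V)(\widehat f\otimes\id_V)$.
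\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Take $A\in\cA_\ad$ and $C\in\cC_\ad$. By \S\ref{ss:tensor}, there is an exact sequence $V'\to V\xrightarrow{p}A\to0$ in $\cB$ with $V,V'\in\cK$. Lemma~\ref{lem:natural} shows that $c^V_C$ induces an isomorphism
\[
\gamma_{C,A}:C\otimes A\to A\otimes C,\qquad\gamma_{C,A}\,(\id_C\otimes p)=(p\otimes\id_C)\,c^V_C.
\]

We check that $\gamma$ is natural in $A$. Let $g:A\to\widetilde A$ be a morphism in $\cA_\ad$, and let $\widetilde p:\widetilde V\to\widetilde A$ be the chosen epimorphism. The pullback of $gp$ and $\widetilde p$ lies in $\cA_\ad$, so it is a quotient of some $W\in\cK$. We get morphisms $q:W\to V$ and $\widetilde q:W\to\widetilde V$ with $gpq=\widetilde p\,\widetilde q$, where $q$ is epic. By Lemma~\ref{lem:natural},
\[
\gamma_{C,\widetilde A}\,(\id_C\otimes gpq)=(\widetilde p\,\widetilde q\otimes\id_C)\,c^W_C=(g\otimes\id_C)\,\gamma_{C,A}\,(\id_C\otimes pq).
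\]
Cancelling the epimorphism $\id_C\otimes pq$ gives naturality. Taking $g=\id$ shows that $\gamma_{C,A}$ is independent of the choices.

Naturality in $C$, and the identities
\[
\gamma_{C\otimes C',A}=(\gamma_{C,A}\otimes\id)(\id\otimes\gamma_{C',A}),\qquad\gamma_{C,A\otimes A'}=(\id\otimes\gamma_{C,A'})(\gamma_{C,A}\otimes\id),
\]
hold for objects of $\cK$, and pass to quotients because $\otimes$ is exact. So the isomorphisms
\[
\id_A\otimes\gamma_{C,A'}\otimes\id_{C'}:(A\otimes C)\otimes(A'\otimes C')\to(A\otimes A')\otimes(C\otimes C')
\]
make $\otimes:\cA_\ad\boxtimes\cC_\ad\to\cB$ a tensor functor.

This functor is a restriction of the equivalence $\cA\boxtimes\cC\simeq\cB$. Hence it is fully faithful, and its image is closed under subquotients. The image is therefore the tensor subcategory generated by $\tE_\cA$ and $\tE_\cC$. By Proposition~\ref{prop:theta}(b), $\tE_\cB\cong\tE_\cC\otimes\tE_\cA$, and this object contains both $\tE_\cA$ and $\tE_\cC$. So the image is $\cB_\ad$.

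(b) The first statement follows from (a) and Proposition~\ref{prop:grading}. Let $G_\cA,G_\cC\subset U(\cB)$ be the supports of $\cA$ and $\cC$. The simple objects of $\cB$ are the products $A\otimes C$ of simple objects, so $U(\cB)=G_\cA G_\cC$. By (a), such a product has degree $1$ exactly when $A\in\cA_\ad$ and $C\in\cC_\ad$. It follows that $G_\cA\cap G_\cC=1$, and that the induced gradings of $\cA$ and $\cC$ have trivial components $\cA_\ad$ and $\cC_\ad$.
\end{proof}

\begin{example}
If $\cA=\cA_\ad$ and $\cC=\cC_\ad$, then the Deligne product is the only exact factorization into $\cA$ and $\cC$. At the other extreme, let $G=F\Gamma$ be an exact factorization of a finite group. For the category of $G$-graded vector spaces, all three adjoint subcategories are $\Vect$, and Theorem~\ref{thm:main}(b) returns $G=F\Gamma$.
\end{example}

\subsection{Extensions}\label{ss:ext}

\begin{corollary}\label{cor:ext}
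Suppose that $\kk$ has characteristic zero. Every extension of $\cC$ by $\cA$ with respect to $\cM$ is Morita equivalent to a graded extension of $(\cA^*_\cM)_\ad\boxtimes\cC_\ad$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}(b) to the exact factorization in Proposition~\ref{prop:gelaki}.
\end{proof}

Graded extensions of fusion categories are classified by homotopy-theoretic data \cite{ENO10}. Through Corollary~\ref{cor:ext}, that theory applies to all of their extensions.

\section{Closure properties for fusion categories}\label{sec:closure}

We introduce stable classes of fusion categories [\S\ref{ss:stable}], and show that they are closed under all factorizations and extensions [\S\ref{ss:closure}].

\begin{hypothesis}
For the rest of the article, $\kk$ has characteristic zero.
\end{hypothesis}

\subsection{Stable classes}\label{ss:stable}

\begin{definition}
A class $\fX$ of fusion categories is {\it stable} if it is closed under tensor subcategories, tensor opposites, Deligne products, Morita equivalence, and graded extensions.
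\end{definition}

\begin{example}\label{ex:stable}
\begin{enumerate}[(a)]
\item The weakly group-theoretical fusion categories form a stable class \cite[Proposition~4.1]{ENO11}.
\item Over $\mathbb{C}$, so do the unitarizable fusion categories. Only the last two conditions need comment. Semisimple module categories over a unitary fusion category are unitarizable \cite{CGGH}, and unitary structures are unique \cite{Reu}. So every unitary fusion category is completely unitary in the sense of \cite{GHR}, and that property passes to Morita equivalent categories and to graded extensions \cite[\S5]{GHR}.
\end{enumerate}
\end{example}

We use the following facts on de-equivariantization from \cite[\S4]{DGNO}. Let $\cK$ be a braided fusion category, and let $\Rep(G)\subset\cK$ be a Tannakian subcategory with regular algebra $O$. The category $\cK_O$ of $O$-modules is a fusion category of dimension $\FPdim(\cK)/|G|$, and $\cK$ is its $G$-equivariantization. Moreover, $\cK_O$ is a graded extension of the braided category $(\Rep(G)')_O$, which is nondegenerate if $\cK$ is. If $\Rep(G)$ is the largest Tannakian subcategory of the symmetric center of $\cK$, then $\cK_O$ is braided, with symmetric center $\Vect$ or $\sVect$.

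\begin{lemma}\label{lem:stable}
Let $\fX$ be a stable class.
\begin{enumerate}[\upshape (a)]
\item $\fX$ is closed under Drinfeld centers, equivariantizations, and images of surjective tensor functors.
\item If $\Psi:\cK\to\cL$ is a braided tensor functor of braided fusion categories and $\cL\in\fX$, then $\cK\in\fX$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The center $\cZ(\cD)$ is Morita equivalent to $\cD\boxtimes\cD^{\otimes\mathrm{op}}$, and an equivariantization $\cD^G$ is Morita equivalent to the graded extension $\cD\rtimes G$. If $\cD\to\cL$ is surjective, then $\cL$ is an indecomposable $\cD$-module category, and right multiplication identifies $\cL$ with a tensor subcategory of $\cD^*_\cL$ \cite[Proposition~5.3]{ENO05}.

(b) Replacing $\cL$ by a subcategory, we may assume that $\Psi$ is surjective. It then maps the symmetric center of $\cK$ into that of $\cL$. Let $\Rep(G)$ be the largest Tannakian subcategory of the former, with regular algebra $O$. Choose a connected direct factor $O'$ of the commutative separable algebra $\Psi(O)$. We obtain a braided tensor functor
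\[
\cK_O\to\cL_{O'},\qquad M\mapsto\Psi(M)\otimes_{\Psi(O)}O'.
\]
Its source has symmetric center $\Vect$ or $\sVect$, so it is fully faithful by \cite[Corollary~3.26]{DMNO}. Its target is a surjective image of $\cL$. Hence $\cK_O\in\fX$, and so is its equivariantization $\cK$.
\end{proof}

\subsection{Closure under factorizations and extensions}\label{ss:closure}

\begin{theorem}\label{thm:closure}
Let $\fX$ be a stable class, and take $\cA,\cC\in\fX$. Suppose that a fusion category $\cB$ has a factorization into $\cA$ and $\cC$, not necessarily exact, or is an extension of $\cC$ by $\cA$. Then $\cB\in\fX$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:gelaki}, it suffices to treat factorizations. Let $\cK\subset\cZ(\cB)$ be generated by $\tE_{\cB/\cC}$.

Since $\theta$ is monic [Proposition~\ref{prop:theta}], the objects of $\cK$ lie in $\cA$. By Lemma~\ref{lem:centralizer}(b), the objects of $\cK'$ lie in $\cC$. Restricting half-braidings therefore gives braided tensor functors
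\[
\cK\to\cZ(\cA),\qquad\cK'\to\cZ(\cC).
\]
So $\cK,\cK'\in\fX$ by Lemma~\ref{lem:stable}.

The category $\cS:=\cK\cap\cK'$ is symmetric. By \eqref{eq:double}, its centralizer $\cS'$ is generated by $\cK$ and $\cK'$. Thus $\cS'$ is a surjective image of $\cK\boxtimes\cK'$, and $\cS'\in\fX$.

Let $\Rep(G)$ be the largest Tannakian subcategory of $\cS$, with regular algebra $O$. It has index at most $2$ in $\cS$. The nondegenerate category $\cD:=(\Rep(G)')_O$ contains $(\cS')_O$, which lies in $\fX$ as a surjective image of $\cS'$. If $\cS=\Rep(G)$, then $\cD=(\cS')_O$. Otherwise, $\cS_O\simeq\sVect$, and the double braiding with its odd line defines a nontrivial $\mathbb{Z}/2$-grading of $\cD$. The trivial component contains $(\cS')_O$, and the two coincide because $(\cS')_O$ has index $2$ by \eqref{eq:double}. In both cases, $\cD\in\fX$.

Finally, $\cZ(\cB)_O$ is a graded extension of $\cD$, the center $\cZ(\cB)$ is an equivariantization of $\cZ(\cB)_O$, and $\cB$ is a surjective image of $\cZ(\cB)$. Hence $\cB\in\fX$.
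\end{proof}

With Example~\ref{ex:stable}, this settles the extension problem.

\begin{corollary}\label{cor:wgt}
The class of weakly group-theoretical fusion categories is closed under extensions and factorizations. The same holds for unitarizable fusion categories over $\mathbb{C}$. \qed
\end{corollary}

\begin{question}
Theorem~\ref{thm:main} needs exactness but not semisimplicity, while Theorem~\ref{thm:closure} needs semisimplicity but not exactness. Is there a structure theorem for all factorizations of finite tensor categories?
\end{question}

\section{Extensions of Hopf algebras}\label{sec:hopf}

Lastly, we describe extensions at the level of Hopf algebras [\S\ref{ss:commuting}], and draw consequences for composition factors [\S\ref{ss:factors}].

\begin{notation}
Hopf algebras are finite-dimensional, with antipode $S$ and $\Delta(h)=h_{(1)}\otimes h_{(2)}$. We write $\Rep(H)$ and $\Comod(H)$ for the categories of finite-dimensional left modules and left comodules.

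Fix a normal Hopf subalgebra $K\subset H$, so that $HK^+=K^+H$, and let $\pi:H\to\oH:=H/HK^+$ be the projection. Then $K=H^{\mathrm{co}\,\pi}$. Moreover, $\Rep(H)$ is an extension of $\Rep(K)$ by $\Rep(\oH)$ with respect to $\Vect$ \cite{BN}.
\end{notation}

For any Hopf surjection $\varphi:L\to L'$, we have $\dim L=\dim L^{\mathrm{co}\,\varphi}\dim L'$ \cite{Sch}. In particular, every Hopf subalgebra $L\subset H$ satisfies
\begin{equation}\label{eq:dim}
\dim L=\dim(L\cap K)\,\dim\pi(L).
\end{equation}

\subsection{A commuting Hopf subalgebra}\label{ss:commuting}
The coend of $\Comod(\oH)$, which is dual to the end algebra, is $\oH$ with the adjoint coaction $h\mapsto h_{(1)}S(h_{(3)})\otimes h_{(2)}$. Let $\oH_\ad$ be the Hopf subalgebra generated by the coefficients of this coaction; compare \cite{CK}. Then $\Comod(\oH)_\ad=\Comod(\oH_\ad)$.

By Proposition~\ref{prop:grading}, $\oH$ is a direct sum of subcoalgebras $\oH_g$, indexed by $G:=U(\Comod(\oH))$, with $\oH_g\oH_h\subset\oH_{gh}$ and $\oH_1=\oH_\ad$. So we have a Hopf surjection
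\[
q:\oH\to\kk G,\qquad q(h)=\varepsilon(h)g\quad\text{for }h\in\oH_g,
\]
with coinvariants $\oH_\ad$. In particular, $\oH_\ad$ is normal in $\oH$.

The next result is the Hopf form of the lifting of an end algebra to the center. It is in the spirit of the theorem that quantum automorphism groups of finite quantum groups are classical \cite{KSW}.

\begin{theorem}\label{thm:hopf}
There is a Hopf subalgebra $C\subset H$ which commutes elementwise with $K$, and satisfies $\pi(C)=\oH_\ad$. Moreover, $KC$ is the algebra of coinvariants of $q\pi:H\to\kk G$.
\end{theorem}

\begin{proof}
Define $\delta:H\to H\otimes\oH$ by $\delta(h):=h_{(1)}S(h_{(3)})\otimes\pi(h_{(2)})$. For $k\in K$, we have $\pi(k)=\varepsilon(k)1$, and so
\[
\delta(hk)=\varepsilon(k)\,\delta(h),\qquad\delta(kh)=k_{(1)}\,h_{(1)}S(h_{(3)})\,S(k_{(2)})\otimes\pi(h_{(2)}).
\]
By the first identity, $\delta$ vanishes on $HK^+$. It thus induces an $H$-comodule structure on $\oH$, which lifts the adjoint coaction. The coefficients of this comodule generate a subbialgebra $C\subset H$. It is a Hopf subalgebra, as $H$ is finite-dimensional, and $\pi(C)=\oH_\ad$.

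Since $HK^+=K^+H$, we also have $\delta(kh)=\varepsilon(k)\delta(h)$. By the second identity, each coefficient $c$ then satisfies $k_{(1)}cS(k_{(2)})=\varepsilon(k)c$. Hence $kc=k_{(1)}cS(k_{(2)})k_{(3)}=ck$.

So $KC$ is a Hopf subalgebra on which $q\pi$ is trivial. By \eqref{eq:dim}, its dimension is $\dim K\dim\oH_\ad=\dim H/|G|$. This is the dimension of $H^{\mathrm{co}\,q\pi}$.
\end{proof}

Recall that a Hopf algebra is {\it simple} if it has no proper nontrivial normal Hopf subalgebra.

\begin{corollary}\label{cor:split}
Suppose that $K$ has no central Hopf subalgebra other than $\kk$, and that $\oH_\ad=\oH$. Then $H\cong K\otimes\oH$ as Hopf algebras. This applies when $K$ is simple and noncommutative, and $\oH$ is simple and noncocommutative.
\end{corollary}

\begin{proof}
Here $G=1$, so $H=KC$. The Hopf subalgebra $K\cap C$ is central in $K$, so it is $\kk$. By \eqref{eq:dim}, $\pi$ restricts to an isomorphism $C\cong\oH$. Multiplication $K\otimes C\to H$ is then a surjective Hopf map between Hopf algebras of equal dimension.

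For the last statement, note that central Hopf subalgebras of $K$ are normal. Also, if $\oH$ is simple and $\oH_\ad\ne\oH$, then $\oH_\ad=\kk$ and $\oH\cong\kk G$.
\end{proof}

\begin{example}
Taft algebras are simple, noncommutative and noncocommutative. So every extension of one Taft algebra by another is their tensor product. Likewise, if $F$ and $\Gamma$ are nonabelian finite simple groups, the only extension with $K=\kk F$ and $\oH=\kk^\Gamma$ is $\kk F\otimes\kk^\Gamma$.
\end{example}

\subsection{Composition factors}\label{ss:factors}
Splitting a Hopf algebra repeatedly into a normal Hopf subalgebra and its quotient ends in a list of simple Hopf algebras, its {\it composition factors}. Natale proved that this list is independent of the choices, up to order and isomorphism \cite{Nat15}.

\begin{theorem}\label{thm:factors}
Let $H_1,\dots,H_r$ be the composition factors of $H$, with multiplicity, that are neither commutative nor cocommutative. Then $\Rep(H)$ is obtained from $\Rep(H_1)\boxtimes\dots\boxtimes\Rep(H_r)$ by a finite sequence of Morita equivalences and graded extensions. For $r=0$, the product is $\Vect$.
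\end{theorem}

\begin{proof}
We use induction on $\dim H$. If $H$ is commutative or cocommutative, then it is a group algebra or the dual of one. In that case $r=0$, and $\Rep(H)$ is Morita equivalent to a category of group-graded vector spaces. If $H$ is any other simple Hopf algebra, there is nothing to prove.

Otherwise, choose $K$ proper and nontrivial. The dual of $\Rep(\oH)$ with respect to $\Vect$ is the category of $\oH$-comodules. Its adjoint subcategory is the category of $\oH_\ad$-comodules, which is Morita equivalent to $\Rep(\oH_\ad)$. Applying the discussion of \S\ref{ss:commuting} to $K^*$ gives $\Rep(K)_\ad=\Rep(K_1)$, where $K_1$ is the quotient of $K$ by a normal Hopf subalgebra of the form $\kk^\Gamma$. By Corollary~\ref{cor:ext}, $\Rep(H)$ is thus obtained from
\[
\Rep(\oH_\ad)\boxtimes\Rep(K_1)
\]
by the allowed operations.

The composition factors of $H$ are those of $\kk^\Gamma$, $K_1$, $\oH_\ad$ and $\kk G$. So $H_1,\dots,H_r$ all come from $K_1$ and $\oH_\ad$, to which the induction hypothesis applies. Both operations are compatible with Deligne products, and the result follows.
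\end{proof}

A semisimple Hopf algebra $H$ is {\it weakly group-theoretical} if $\Rep(H)$ is, or equivalently, if $\Comod(H)$ is. Over $\mathbb{C}$, it admits the structure of a Kac algebra exactly when these categories are unitarizable. Indeed, the fiber functor is then unitarizable as well, by Example~\ref{ex:stable}(b).

\begin{corollary}\label{cor:hopf}
Let $H$ be a semisimple Hopf algebra.
\begin{enumerate}[\upshape (a)]
\item Suppose that $H$ is an extension of two Hopf algebras, or the product $L_1L_2$ of two Hopf subalgebras. If both are weakly group-theoretical, then so is $H$. Over $\mathbb{C}$, if both admit Kac algebra structures, then so does $H$.
\item If all composition factors of $H$ are weakly group-theoretical, then so is $H$. In this case, the dimension of every simple $H$-module divides $\dim H$.
\item A semisimple Hopf algebra of least dimension that is not weakly group-theoretical, if one exists, is simple.
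\end{enumerate}
\end{corollary}

\begin{proof}
(a) For extensions, apply Corollary~\ref{cor:wgt} to $\Rep(H)$. If $H=L_1L_2$, then multiplication $L_1\otimes L_2\to H$ is a surjective map of comodules, and every finite-dimensional comodule embeds in a direct sum of copies of $H$. So $\Comod(L_1)$ and $\Comod(L_2)$ form a factorization of $\Comod(H)$, and Corollary~\ref{cor:wgt} applies again.

(b) The first statement follows from (a) by induction on $\dim H$. The second holds because weakly group-theoretical fusion categories have the Frobenius property \cite[Theorem~1.5]{ENO11}.

(c) Normal Hopf subalgebras and quotients of $H$ are semisimple, so this follows from (a).
\end{proof}

\end{document}
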